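# The sharp Hölder exponent in the Cohn-Vossen stability problem for convex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^3$ be any convex body. We prove that every intrinsic $\varepsilon$-isometry from $\partial K$ to another closed convex surface is within $C(K)\sqrt\varepsilon\,\log^2(1/\varepsilon)$ of an isometry of $\mathbb R^3$. We also construct a body for which no bound $C(K)\sqrt\varepsilon$ holds. So Hölder stability holds at every convex body exactly for the exponents below $1/2$. The best exponent previously claimed was Volkov's $1/24$.

## 1. Introduction

A *convex body* is a compact convex subset of $\mathbb R^3$ with nonempty interior. Its boundary carries the intrinsic length metric. Pogorelov [10] proved that every isometry between two such boundaries extends to an isometry of $\mathbb R^3$. The Cohn-Vossen problem asks for a quantitative version: how far from an ambient isometry can a map be if it changes intrinsic distances by at most $\varepsilon$?

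**Previous results.** The best general estimate I know of is Volkov's bound $C\varepsilon^{1/24}$ from 1968 [13]. Prosanov [11, §§1.1, 1.4] reports that he cannot reconstruct important steps of that proof, and lists the recovery of a proof as an open direction.

**New results.** An *$\varepsilon$-correspondence* between $(\partial K,d)$ and $(\partial K',d')$ is a set $\mathcal R\subset\partial K\times\partial K'$ that projects onto both factors and satisfies
$$|d(a,b)-d'(a',b')|\le\varepsilon\qquad\text{for all }(a,a'),(b,b')\in\mathcal R.$$
The graph of a homeomorphism that changes distances by at most $\varepsilon$ is an example. Put
$$\operatorname{dev}\mathcal R=\inf_{I}\ \sup_{(a,a')\in\mathcal R}|a-Ia'|,$$
where $I$ ranges over the isometries of $\mathbb R^3$.

**Theorem A.** *For every convex body $K$ there are $C,\varepsilon_0>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and $\mathcal R$ is an $\varepsilon$-correspondence between $\partial K$ and the boundary of any convex body, then*
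$$\operatorname{dev}\mathcal R\le C\sqrt\varepsilon\,\log^2(1/\varepsilon).$$

**Theorem B.** *There are convex bodies $K,K_k'$, numbers $\varepsilon_k\to0$, and homeomorphisms $\partial K\to\partial K_k'$ whose graphs $\mathcal R_k$ are $\varepsilon_k$-correspondences, such that $\operatorname{dev}\mathcal R_k/\sqrt{\varepsilon_k}\to\infty$.*

Thus an estimate $\operatorname{dev}\mathcal R\le C(K)\varepsilon^\alpha$ for small $\varepsilon$ holds for every $K$ **if and only if $\alpha<1/2$**. No smoothness or curvature assumption is made on either body. A homeomorphism as in Theorem A extends radially to the solid bodies with distortion $O(\sqrt\varepsilon\log^2(1/\varepsilon))$, which is the form of conclusion asked for in [11].

The constants in Theorem A depend on $K$ and are not effective, because Section 3 uses compactness and Pogorelov's theorem. I do not obtain a constant depending only on the diameter, and I do not determine the optimal logarithmic correction.

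**Method.** The starting point is the mechanism of Gladbach and Olbermann [4] for convex elastic sheets. Testing the strain against the cofactor matrix of a Hessian controls the change in Monge–Ampère measure. Weighted null-Lagrangian identities and Alexandrov's maximum principle then turn this weak control into pointwise control.

Section 2 develops this mechanism on a closed convex surface. The test functions come from an obstacle problem, a device used for weak-type inequalities in [9] and [2]. Sections 3–5 reduce Theorem A to that linear estimate. They use the classical midpoint construction of Cohn-Vossen and Pogorelov, together with Minty's correspondence between nonexpansive and monotone maps [7]. Section 6 proves Theorem B.

## 2. A linear estimate

**Proposition 1.** *Let $R\ge1$ and $0<\delta\le1/2$. Let $\Sigma\subset B(0,R)$ be a smooth closed convex surface enclosing $B(0,1/R)$, with second fundamental form $h$ and principal curvatures at least $\delta^2$. Let $\tau:\Sigma\to\mathbb R^3$ be smooth, with $|\tau|+|d\tau|\le R$ and*
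$$|\xi\cdot d\tau(\xi)|\le\kappa\,h(\xi,\xi)\qquad\text{for all tangent vectors }\xi.$$
*Then for all $Y,Y'\in\Sigma$,*
$$|(\tau(Y)-\tau(Y'))\cdot(Y-Y')|\le C(R)\,\big(\kappa\log(1/\delta)+\delta\big).$$

In this section constants depend only on $R$.

### Identities

Write $\Sigma=\{Y(u)=u/\rho(u):u\in S^2\}$, and let $\sigma$ be area measure on $S^2$. For functions on $S^2$ put $H\phi=\nabla^2\phi+\phi\,\mathrm{Id}$, and define
$$A=H\rho,\qquad d\mu=\det A\,d\sigma,\qquad \mathcal L\phi=\operatorname{tr}(A^{-1}H\phi),\qquad |M|_A^2=\operatorname{tr}\big((A^{-1}M)^2\big).$$
The pullback of $h$ is $A/(\rho\sqrt{\rho^2+|\nabla\rho|^2})$, so it is comparable to $A$. The measure $\mu$ is the surface area measure of the convex body with support function $\rho$. Hence $c\le\mu(S^2)\le C$, and Cauchy's projection formula gives
$$\int|v\cdot u|\,d\mu(u)\ge c|v|\qquad(v\in\mathbb R^3).\tag{1}$$
We write $\|\cdot\|_2$ for the norm of $L^2(\mu)$. Note that $\mathcal L\rho=2$ and that $H$ annihilates linear functions.

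The tensor $\operatorname{cof}H\phi$ is divergence free, and the mixed volume form
$$V(\phi_1,\phi_2,\phi_3)=\int\phi_1\,\operatorname{cof}H\phi_2:H\phi_3\,d\sigma$$
is symmetric [12]. Consequently $\mathcal L$ is symmetric in $L^2(\mu)$, and
$$2\int\rho\det H\phi\,d\sigma=\int\phi\,\mathcal L\phi\,d\mu.\tag{2}$$
Since $|H\phi|_A^2=(\mathcal L\phi)^2-2\det H\phi/\det A$, it follows that
$$\int\rho\,|H\phi|_A^2\,d\mu=\int\big(\rho(\mathcal L\phi)^2-\phi\,\mathcal L\phi\big)\,d\mu.\tag{3}$$
This is a form of the centro-affine Bochner formula [6]. By density it holds on $W^{2,2}$.

Decompose $\tau=\zeta u+v$ with $v\perp u$, and put $w=\rho v-\zeta\nabla\rho$. The form $\mathsf E=\rho^2\,dY\cdot d\tau$ satisfies $-C\kappa A\le\mathsf E\le C\kappa A$. Differentiation gives
$$\mathsf E(\xi,\xi)=\rho\,(\zeta|\xi|^2+\xi\cdot\nabla_\xi v)-d\rho(\xi)\,(d\zeta(\xi)-v\cdot\xi),$$
that is,
$$\mathsf E=\zeta A+\operatorname{sym}\nabla w.\tag{4}$$
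Testing (4) against $\operatorname{cof}H\phi$ eliminates $w$ and yields
$$\Big|\int\zeta\,\mathcal L\phi\,d\mu\Big|\le C\kappa\int|H\phi|_A\,d\mu\qquad(\phi\in W^{2,2}).\tag{5}$$

### Two lemmas

**Lemma 2.** *For smooth $\phi$ we have $\inf_{\ell\ \mathrm{linear}}\|\phi-\ell\|_\infty\le C\|\mathcal L\phi\|_2$.*

*Proof.* Call the left side $m$, and let $g=\|\mathcal L\phi\|_2$. Pointwise, $\det H\phi\le\frac14(\mathcal L\phi)^2\det A$. Hence $\int(\det H\phi)_+\,d\sigma\le g^2/4$, and (2) gives $\int(\det H\phi)_-\,d\sigma\le C(g^2+mg)$. So the form
$$Q(\phi,\psi)=-V(1,\phi,\psi)=\int(\nabla\phi\cdot\nabla\psi-2\phi\psi)\,d\sigma$$
satisfies
$$Q(\phi,\phi)\le C(g^2+mg),\qquad |Q(\phi,\rho)|\le Cg,\qquad Q(\rho,\rho)=-2\mu(S^2)\le-c.$$

Write $Q(\phi,\phi)=a_\phi^2-b_\phi^2$ with $a_\phi,b_\phi\ge0$, where the two terms come from the spherical harmonics of degree at least $2$ and of degree $0$. Since $c\le b_\rho\le C$, the third inequality gives $a_\rho\le(1-c)b_\rho$. The second then gives $b_\phi\le(1-c)a_\phi+Cg$. With the first, we obtain
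$$\|\phi-\ell\|_{H^1(\sigma)}^2\le C(a_\phi^2+b_\phi^2)\le C(g^2+mg),$$
where $\ell$ is the degree-one part of $\phi$.

Around any $u\in S^2$ there is a circle of radius between $1/2$ and $1$ on which $|\phi-\ell|\le C\|\phi-\ell\|_{H^1(\sigma)}$. Restrict the one-homogeneous extension of $\phi-\ell$ to the tangent plane at $u$. On the disc corresponding to this circle, its Hessian determinant is a bounded positive multiple of $\det H\phi$. Alexandrov's maximum principle [3, Lemma 9.2] gives
$$|\phi-\ell|(u)\le C\|\phi-\ell\|_{H^1(\sigma)}+Cg.$$
Thus $m^2\le C(g^2+mg)$, and so $m\le Cg$. ∎

Put $\mathcal L_0=\mathcal L-3/\rho$. Since $\mathcal L_0\rho=-1$, this operator obeys the maximum principle. It is also coercive:
$$-\int\phi\,\mathcal L_0\phi\,d\mu=\int\rho^2\operatorname{cof}A\,\nabla(\phi/\rho)\cdot\nabla(\phi/\rho)\,d\sigma+\int\phi^2\rho^{-1}d\mu.\tag{6}$$

**Lemma 3.** *Suppose $0\le F\le2\lambda$ and $\int\rho F\,d\mu\le1$. Then there is $\phi\in W^{2,2}$ such that, with $F'=F+\mathcal L_0\phi$,*
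$$0\le F'\le\lambda,\qquad\int\rho F'\,d\mu\le1,\qquad\int|H\phi|_A\,d\mu\le C.$$

*Proof.* Minimize $\int\big(-\frac12\phi\,\mathcal L_0\phi+(\lambda-F)\phi\big)d\mu$ over nonnegative $\phi\in H^1$. The coefficients are smooth and elliptic, so standard obstacle theory applies [5, Ch. IV]. The minimizer lies in $W^{2,p}$ for all $p<\infty$, and $F'\le\lambda$ with equality on $O=\{\phi>0\}$.

Almost everywhere outside $O$ we have $H\phi=0$ and $F'=F$. Hence $F'\ge0$. Also
$$\int\rho F'd\mu=\int\rho F\,d\mu-\int\phi\,d\mu\le1,$$
so $\mu(O)\le C/\lambda$.

Since $|\mathcal L_0\phi|\le\lambda$, the maximum principle gives $\phi\le\lambda\rho$, and therefore $|\mathcal L\phi|\le4\lambda$. By (3) and Cauchy–Schwarz, $\int|H\phi|_A\,d\mu\le C\lambda\mu(O)\le C$. ∎

### Proof of Proposition 1

Subtract a constant vector from $\tau$ so that $\zeta$ is orthogonal in $L^2(\mu)$ to the linear functions. By (1) this vector is bounded, so $\zeta$ is still $C$-Lipschitz.

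By Lemma 2, the kernel of $\mathcal L$ consists of the linear functions. We can therefore solve $\mathcal L\phi=\zeta$. Lemma 2 and (3) give $\||H\phi|_A\|_2\le C\|\zeta\|_2$. Then (5) gives
$$\|\zeta\|_2\le C\kappa.$$
Next solve $\mathcal L_0\psi=\zeta/\rho$. By (6), $\|\psi\|_2\le C\kappa$, and hence $\|\mathcal L\psi\|_2\le C\kappa$. Lemma 2 and (1) give $\|\psi\|_\infty\le C\kappa$.

Let $B\subset S^2$ be a disc of radius $\delta$, and let $F=1_B/\int_B\rho\,d\mu$. Then $F\le C\delta^{-6}$. Apply Lemma 3 repeatedly, halving the upper bound each time, and let $G$ be the sum of the resulting functions. After at most $C\log(1/\delta)$ steps,
$$\mathcal L_0G=F_*-F,\qquad0\le F_*\le1,\qquad\int|HG|_A\,d\mu\le C\log(1/\delta).$$
By (5) and the symmetry of $\mathcal L_0$,
$$\int\zeta F\,d\mu=\int\zeta F_*\,d\mu-\int\zeta\,\mathcal LG\,d\mu+3\int\psi\,(F_*-F)\,d\mu=O(\kappa\log(1/\delta)).$$
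Since $\zeta$ is Lipschitz, $\|\zeta\|_\infty\le CM$, where $M=\kappa\log(1/\delta)+\delta$.

Finally, let $\gamma:[0,\vartheta]\to S^2$ be a unit-speed minimizing arc from $u$ to $u'$. The integral of $A(\dot\gamma,\dot\gamma)$ over the whole great circle is $\int(\rho''+\rho)\le C$. So by (4), $w\cdot\dot\gamma$ changes by at most $CM$ along $\gamma$. The proposition follows from
$$(\tau(u)-\tau(u'))\cdot(Y(u)-Y(u'))=\frac{\sin\vartheta}{\rho(u)\rho(u')}\,\big[w\cdot\dot\gamma\big]_0^\vartheta+O(\|\zeta\|_\infty).\qquad∎$$

## 3. Almost isometries do not reverse vectors

In Sections 3–5, constants may depend on $K$, and $\varepsilon$ is small. Besides Pogorelov's theorem we use three classical facts; see [1] and [10, Chs. I–II].

* **Convergence.** Suppose closed convex sets converge locally to a convex set with nonempty interior and connected boundary. Then intrinsic distances between converging boundary points converge. If convex bodies converge to a set without interior, their boundaries converge as metric spaces to a doubled planar domain, a segment or a point.
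* **Alexandrov's theorema egregium.** The intrinsic curvature of a Borel subset of a convex surface equals the area of its spherical image.
* **Liberman's lemma.** If $\gamma$ is a unit-speed shortest path on a convex surface and $v\cdot n<0$ for all outer unit normals $n$ along $\gamma$, then $v\cdot\gamma$ is convex.

**Lemma 4.** *For fixed $K$, $\operatorname{dev}\mathcal R\to0$ as $\varepsilon\to0$, uniformly in the second body and in $\mathcal R$.*

*Proof.* Take a sequence with $\varepsilon\to0$. After translating and passing to a subsequence, the second bodies converge. If the limit has interior, the correspondences subconverge to an isometry, and Pogorelov's theorem applies.

Otherwise $\partial K$ is isometric to a doubled planar domain. By Pogorelov's theorem, the exchange of the two sheets extends to an isometry of $\mathbb R^3$. It fixes a simple closed curve, so it is the reflection in a plane $\Pi$. Then $\partial K\setminus\Pi$ is intrinsically flat. But its spherical image contains a neighbourhood of the normals to $\Pi$, which contradicts the theorema egregium. ∎

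Write $K_0=K$, with $0\in\operatorname{int}K$. Place the second body $K_1$ so that corresponding points are at distance at most $\operatorname{dev}\mathcal R+\varepsilon$. Let $S_i=\partial K_i$ have intrinsic metric $d_i$. Both bodies lie between two fixed balls, so $d_i(x,x')\le C|x-x'|$.

Consider a sequence of such configurations $K_0^j=K$, $K_1^j$, $\mathcal R_j$, with $\varepsilon_j\to0$. Take $(a_0^j,a_1^j)\in\mathcal R_j$ and bounded scales $r_j$ with $\varepsilon_j/r_j\to0$. Along a subsequence, $(K_i^j-a_i^j)/r_j\to C_i$, and the rescaled correspondences converge to an isometry $f:\partial C_0\to\partial C_1$ with $f(0)=0$.

**Lemma 5.** *One of the following holds.*

*(a) $C_0=C_1$ and $f$ is the identity.*

*(b) In orthonormal coordinates $(z,w)\in\mathbb R\times\mathbb C$, each $C_i$ is the region above a cylinder $\{(z,c_i(\sigma))\}$, and $f(z,c_0(\sigma))=(z,c_1(\sigma))$. Here $c_i(0)=0$ and $c_i'=e^{\mathrm i\phi_i}$, with $\phi_i$ nondecreasing and $|\phi_i|\le\beta<\pi/2$.*

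*Proof.* If $r_j\not\to0$, then (a) holds. So assume $r_j\to0$ and $a_i^j\to a$. Let $T$ and $N$ be the tangent and normal cones of $K$ at $a$, with apex $0$. If $v\in\operatorname{int}T$, then $a_i^j+\lambda v\in K_i^j$ for some fixed $\lambda>0$ and all large $j$. Hence $C_i+T=C_i$.

*Step 1: rays.* Fix a unit vector $t\in\partial T$. We construct intrinsically 1-Lipschitz functions $b_i$ on $\partial C_i$, with $b_i(0)=0$ and $b_0=b_1\circ f$, that have the following property. From every point of $\partial C_i$ there starts a unit-speed ray, with velocity in $t+N$, along which $b_i$ decreases at unit rate.

Choose $\lambda_j\to0$ so slowly that $r_j+|a_i^j-a|=o(\lambda_j)$, that $(K_i^j-a)/\lambda_j\to T$, and that the correspondences rescaled in this way converge to the identity. Choose $(q_0^j,q_1^j)\in\mathcal R_j$ with $(q_i^j-a)/\lambda_j\to t$. Let $b_i$ be a subsequential limit of
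$$\big(d_i(\cdot,q_i^j)-d_i(a_i^j,q_i^j)\big)/r_j.$$
Then $b_0=b_1\circ f$, because $\varepsilon_j=o(r_j)$.

Let $\gamma_j:[0,l_j]\to\partial K_i^j$ be a shortest path to $q_i^j$ from a point within $O(r_j)$ of $a_i^j$. Then $l_j/\lambda_j\to1$, so at scale $\lambda_j$ the path converges to the segment $[0,t]$. For $v\in\operatorname{int}T$ and large $j$, Liberman's lemma gives
$$v\cdot\gamma_j'(s)\le v\cdot\frac{q_i^j-\gamma_j(s)}{l_j-s}=v\cdot t+o(1)$$
uniformly for $s\le l_j/2$. Therefore
$$\operatorname{dist}(\gamma_j',\,t+N)\to0\quad\text{uniformly on }[0,l_j/2].\tag{7}$$
The limits of these paths at scale $r_j$ are the required rays.

*Step 2: $T$ contains a line.* Choose coordinates in which $T=\{\operatorname{Im}w\ge|\operatorname{Re}w|\tan\beta\}$. Since $C_i+T=C_i$, the sets $C_i$ have the form in (b). It remains to identify $f$.

For $t=(1,0)$, the only unit vector in $t+N$ is $t$. Hence $b_i=-z$, and $f$ preserves $z$.

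Now take $t=(0,e^{\mathrm i\beta})$. By (7), the $z$-component of $\gamma_j'$ tends to zero uniformly on $[0,l_j/2]$. Near $a$ the surfaces are uniformly Lipschitz graphs over the $(z,\operatorname{Re}w)$-plane. Since $\gamma_j$ is minimizing, its increments on $[0,s]$ satisfy $s\le C(|\Delta z|+|\Delta\operatorname{Re}w|)$. So $\Delta\operatorname{Re}w\neq0$ for $0<s\le l_j/2$. This increment is positive at $s=l_j/2$, hence positive throughout. The limiting rays therefore have constant $z$ and increasing $\sigma$. Hence $b_i=-\sigma$, and $f$ preserves $\sigma$. This proves (b).

Steps 1 and 2 did not require $K_0^j$ to be constant. They apply whenever both sequences of bodies converge locally to the same convex set with interior and the correspondences converge to the identity.

*Step 3: $T$ contains no line.* Suppose first that $|a_0^j-a|=O(r_j)$. We prove (a), and for this we may move the base points so that $a_0^j=a$. Then $C_0=T\subset C_1$. The normal cone of $C_1$ at $0$ lies in $N$. By the theorema egregium it has the same positive solid angle as $N$, so it equals $N$. Thus $C_1=T$.

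Fix a unit $t\in\partial T$, and suppose that $x\ne0$ and $b_i(x)=-|x|$. The segment $[0,x]$ followed by the ray from $x$ is a minimizing ray from the apex, so it is straight. Its direction $u$ lies in $T\cap(t+N)$. Hence $1=u\cdot u\le u\cdot t$, and $u=t$. The ray from $0$ consists of such points $x$. So for both $i$, the set $\{b_i=-|x|\}$ is the half-line through $t$. Thus $f$ fixes every such half-line pointwise, and (a) holds.

Finally, suppose $r_j'=|a_0^j-a|\gg r_j$. By the case just treated, at scale $r_j'$ both bodies converge to $T$ and the correspondences converge to the identity. The base points converge to a nonzero point of $\partial T$, where the tangent cone contains a line. Step 2, applied to this rescaled sequence, gives (b). ∎

Let $E_i=\mathbb R^3\setminus\operatorname{int}K_i$, and let $\pi_i:E_i\to S_i$ be the nearest-point projection. A *partner* of $y\in E_i$ is any point of $S_{1-i}$ that corresponds to $\pi_iy$.

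**Proposition 6.** *If $y,y'\in E_i$ have partners $p,p'$, then*
$$|y-y'|\le C\big(|(y+p)-(y'+p')|+\varepsilon\big).$$

*Proof.* Otherwise there is a sequence with $\varepsilon_j\to0$ and
$$\varepsilon_j+|y_j+p_j-y_j'-p_j'|=o(r_j),\qquad r_j=|y_j-y_j'|.$$
The $r_j$ are bounded because the partners are. The conclusion of Lemma 5 is symmetric, so we may take $i=0$.

Write $y_j=x_j+\nu_j$ with $x_j=\pi_0y_j$, and similarly for $y_j'$. Rescale by $r_j$ about $(x_j,p_j)$. Along a subsequence, $(x_j'-x_j)/r_j\to x$ and $(\nu_j'-\nu_j)/r_j\to v$, with
$$x+f(x)+v=0,\qquad|x+v|=1,\qquad x\cdot v\ge0.\tag{8}$$
This is impossible in case (a), so (b) holds.

We claim that $v=\nu'-\nu$, where $\nu,\nu'$ are outer normal vectors of $C_0$ at $0$ and $x$, possibly zero. This is clear if $\nu_j/r_j$ is bounded. If it is unbounded, then $0$ and $x$ have a common outer unit normal, so $[0,x]\subset\partial C_0$. Hence $1=|f(x)|\le|x|$, and (8) forces $v=0$.

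The $z$-component of (8) now shows that $x=(0,c_0(\sigma))$. We have $\sigma\ne0$, and by reflection we may assume $\sigma>0$. The vectors $\nu,\nu'$ are nonnegative multiples of $-\mathrm ie^{\mathrm i\alpha}$ and $-\mathrm ie^{\mathrm i\alpha'}$, where $-\beta\le\alpha\le\phi_0\le\alpha'\le\beta$ on $(0,\sigma)$.

Let $\psi$ be the point of $[\alpha,\alpha']$ nearest to $0$. Then $v\cdot e^{\mathrm i\psi}\ge0$, and $|(\phi_0+\phi_1)/2-\psi|\le\beta$ on $(0,\sigma)$. Therefore
$$(x+f(x))\cdot e^{\mathrm i\psi}=\int_0^\sigma2\cos\frac{\phi_0-\phi_1}2\,\cos\Big(\frac{\phi_0+\phi_1}2-\psi\Big)>0.$$
This contradicts (8). ∎

## 4. The midpoint set is almost convex

Define
$$\Gamma=\{(a_0+a_1)/2:(a_0,a_1)\in\mathcal R\},\qquad P=\overline{\operatorname{conv}}\,\Gamma,\qquad s(Y)=\operatorname{dist}(Y,\Gamma).$$
The body $P$ is close to $K$, so it lies between two fixed balls about $0$. Let $\mathcal O$ be the unbounded component of $\{s>A_1\varepsilon\}$. The large constant $A_1$ is fixed in Lemma 7, and earlier constants do not depend on it.

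### Two vector fields

For each $Y\in\overline{\mathcal O}$ and $i=0,1$, there are $y_i\in E_i$ and a partner $p_i$ with
$$y_i+p_i=2Y+O(\varepsilon).$$
To see this, note that partners of $y,y'$ differ by at most $C(|y-y'|+\varepsilon)$. A partition of unity therefore gives a bounded continuous map $\tilde p$ on $E_i$ that is within $C\varepsilon$ of all partners. The map $y\mapsto(y+\tilde p(y))/2$ is proper and sends $S_i$ into $\{s\le C\varepsilon\}$. Its degree is constant on $\mathcal O$ and equals $1$ far away. So its image, which is closed, contains $\overline{\mathcal O}$.

Fix such a choice for each $Y$, and put
$$x_i=\pi_iy_i,\qquad\nu_i=y_i-x_i,\qquad U_i=y_i-Y,\qquad Z=U_0+U_1.$$
Then $p_i=Y-U_i+O(\varepsilon)$. For two points $Y,Y'$, a prime denotes a value at $Y'$, and $\Delta$ denotes the value at $Y'$ minus the value at $Y$. Write $\ell=|\Delta Y|$. Proposition 6 gives
$$|\Delta y_i|\le C(\ell+\varepsilon),\tag{9}$$
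$$|y_i-a_i|\le C\big(|Y-\tfrac12(a_0+a_1)|+\varepsilon\big)\qquad\text{for }(a_0,a_1)\in\mathcal R.\tag{10}$$
Also $s(Y)\le|\nu_i|/2+C\varepsilon$. For large $A_1$ it follows that
$$s(Y)\le|\nu_i|\le Cs(Y),\qquad|Z|\le Cs(Y).\tag{11}$$

Define
$$B_i=\Delta\nu_i\cdot\Delta y_i=|\Delta\nu_i|^2+\nu_i\cdot(x_i-x_i')+\nu_i'\cdot(x_i'-x_i),$$
$$D_i=d_{1-i}(p_i,p_i')^2-|\Delta p_i|^2.$$
The three terms of $B_i$ are nonnegative, and so is $D_i$.

Call $(Y,Y')$ *good* if $\nu_i\cdot(y_i'-x_i)\ge0$ for $i=0,1$. In that case $[y_i,y_i']\subset E_i$. The projection $x(t)=\pi_i(y_i+t\Delta y_i)$ satisfies $|\dot x|^2\le\dot x\cdot\Delta y_i$, so
$$d_i(x_i,x_i')^2\le\Delta x_i\cdot\Delta y_i=|\Delta y_i|^2-B_i.$$
We also have $d_{1-i}(p_i,p_i')\le d_i(x_i,x_i')+\varepsilon$, $\Delta y_i=\Delta Y+\Delta U_i$ and $\Delta p_i=\Delta Y-\Delta U_i+O(\varepsilon)$. Hence, for good pairs,
$$B_i+D_i\le4\,\Delta U_i\cdot\Delta Y+C\varepsilon(\ell+\varepsilon),\tag{12}$$
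$$\Delta U_i\cdot\Delta Y\ge-C\varepsilon\ell.\tag{13}$$
Here (13) follows from (12) if $\ell\ge\varepsilon$, and from (9) otherwise.

**Lemma 7.** *There is $c_0>0$ with the following property. Suppose $[Y,Y']\subset\overline{\mathcal O}$, put $s=s(Y)$, and assume*
$$\varepsilon\ell\le c_0s^2,\qquad(Z(Y'')-Z(Y))\cdot(Y''-Y)\le c_0s^2\quad\text{for all }Y''\in[Y,Y'].$$
*Then $(Y,Y')$ is good, and $Z(Y)\cdot\Delta Y\le Cs^2$.*

*Proof.* Suppose that $Y''\in[Y,Y']$ and that $(Y,Y'')$ is good. Sum (12) over $i$. If $c_0$ is small and $A_1$ is large, this pair satisfies
$$B_i+D_i\le s^2/16.\tag{14}$$
By (11),
$$\nu_i\cdot(y_i''-x_i)\ge|\nu_i|^2-|\nu_i|\sqrt{B_i}-B_i\ge|\nu_i|^2/2.$$
By (9), the pair remains good when $Y''$ moves by at most $\varepsilon$, provided $A_1$ is large. Fix such an $A_1$. Starting from $Y''=Y$, we conclude that $(Y,Y')$ is good and satisfies (14).

In particular $s(Y')\le|\nu_0'|\le Cs$. If $s$ exceeds a fixed positive constant, then $\ell\le Cs$, and the second assertion follows from (11). So assume that $s$ is small.

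Parametrize two curves in $E_1$ at constant speed on $[0,1]$: the segment $\alpha$ from $y_1$ to $y_1'$, and a shortest path $\beta\subset S_1$ from $p_0$ to $p_0'$. Their endpoints differ by $O(s)$, since $y_1-p_0=Z+O(\varepsilon)$. Also $\int|\dot\beta-\Delta p_0|^2=D_0\le s^2$. Hence
$$\|\alpha-\beta\|_\infty+\|\dot\alpha-\dot\beta\|_{L^2}\le Cs.$$
The gauge of $K_1$ at $(1-t)\alpha(t)+t\beta(t)$ is therefore at least $1-Cs\min(t,1-t)$. For a large constant $C'$, the curve
$$\gamma(t)=\big(1+C's\,t(1-t)\big)\big((1-t)\alpha(t)+t\beta(t)\big)$$
thus lies in $E_1$. It joins $y_1$ to $p_0'$, and $\dot\gamma$ is within $Cs$ of a constant in $L^2$. Projecting it to $S_1$ gives
$$d_1(x_1,p_0')^2\le\int|\dot\gamma|^2\le|p_0'-y_1|^2+Cs^2.$$

Since $(p_1,x_1),(x_0',p_0')\in\mathcal R$ and $\varepsilon(\ell+s)\le Cs^2$, it follows that
$$|x_0'-p_1|^2\le|p_0'-y_1|^2+Cs^2.$$
Moreover $\nu_0'\cdot(x_0'-p_1)\le B_0+|\nu_0'||x_0-p_1|\le Cs^2$. Hence
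$$|y_0'-p_1|^2-|p_0'-y_1|^2\le Cs^2.$$
Up to $O(\varepsilon)$, the two vectors on the left are $\Delta Y\pm(Z(Y)+\Delta U_0)$. So $(Z(Y)+\Delta U_0)\cdot\Delta Y\le Cs^2$, and (13) finishes the proof. ∎

**Lemma 8.** *If $Y\in\mathcal O$ and $m\in P$, then $Z(Y)\cdot(m-Y)\le C\varepsilon(1+|Y|)$.*

*Proof.* It suffices to treat $m\in\Gamma$. Let $e=(m-Y)/|m-Y|$, let $t_*$ be the first time at which $Y+te$ meets $\partial\mathcal O$, and put $g(t)=Z(Y+te)\cdot e$. By (11), $g(t_*)\le C\varepsilon$.

Choose $t_1\in[0,t_*]$ with $g(t_1)\ge\sup_{[0,t_*]}g-\varepsilon$. Put $s=s(Y+t_1e)$ and $\ell=\min(t_*-t_1,\,c_0s^2/\varepsilon)$. Lemma 7 applies to the segment with parameters $[t_1,t_1+\ell]$.

If $\ell=t_*-t_1$, then (13) gives $g(t_1)\le g(t_*)+C\varepsilon$. Otherwise Lemma 7 gives $g(t_1)\le Cs^2/\ell\le C\varepsilon$. In both cases $g(0)\le g(t_1)+\varepsilon\le C\varepsilon$. ∎

**Lemma 9.** *The Hausdorff distance between $\Gamma$ and $\partial P$ is at most $C\sqrt\varepsilon$.*

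*Proof.* We first show that
$$s\le C\sqrt\varepsilon\quad\text{on }\mathcal O\cap P.\tag{15}$$
Take $X\in\mathcal O\cap P$ with $s=s(X)\ge\sqrt\varepsilon$. Then $B(X,s/2)\subset\mathcal O$. This ball contains a ball $B(Y,2cs)\subset P$. By Lemma 8, $|Z|\le C\varepsilon/s$ on $B(Y,cs)$.

Let $n=\nu_0(Y)/|\nu_0(Y)|$ and $Y'=Y+c'sn$. For a small constant $c'<c$, the pair $(Y,Y')$ is good by (9) and (11). The point $y_0+2c'sn$ has partner $p_0$, so Proposition 6 gives $y_0'=y_0+2c'sn+O(\varepsilon)$. Thus $\Delta U_0=c'sn+O(\varepsilon)$. Applying (13) to $U_1$, we get
$$c's-C\varepsilon\le\Delta Z\cdot n\le C\varepsilon/s,$$
which proves (15).

Let $X\in\partial P$ have outer unit normal $n$. Then $s(X+tn)\ge\max(t,s(X)-t)$ for $t\ge0$. So either $s(X)\le2A_1\varepsilon$, or $X\in\mathcal O$ and (15) applies.

Conversely, let $m=(a_0+a_1)/2\in\Gamma$, and let $n$ be an outer unit normal of $K_0$ at $a_0$. The point $a_0+2tn$ has partner $a_1$ and lies at distance $2t$ from $S_0$. Proposition 6 gives $s(m+tn)\ge ct-C\varepsilon$. For $t\ge C\sqrt\varepsilon$ the point $m+tn$ therefore lies in $\mathcal O$, and by (15) it lies outside $P$. ∎

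## 5. Proof of Theorem A

Let $\delta=A_2\sqrt\varepsilon$ and $L=\log(1/\delta)$. The constant $A_2\ge1$ is chosen in Step 1, and constants before that choice do not depend on it. Let $\rho_P$ be the gauge of $P$, and set
$$\Omega=(1+5\delta)P,\quad W=\{1+\delta<\rho_P<1+5\delta\},\quad W'=\{1+2\delta\le\rho_P\le1+4\delta\}.$$
Then $W\subset\mathcal O$, and Lemma 9 gives $c\delta\le s\le C\delta$ on $W$.

With $\Omega^\circ$ the polar body, define for $Y\in\operatorname{int}\Omega$
$$\|\xi\|_Y=\max_{\theta\in\Omega^\circ}\frac{|\theta\cdot\xi|}{1-\theta\cdot Y},\qquad\mathsf B(Y,\eta)=\{Y+\xi:\|\xi\|_Y\le\eta\}.$$
These sets are the Macbeath regions of $\Omega$: we have $\|\xi\|_Y\le1$ exactly when $Y\pm\xi\in\Omega$.

On $\mathsf B(Y,\eta)$, each denominator changes by a factor in $[1-\eta,1+\eta]$. So for $Y\in W'$ and $\eta\le1/4$, the set $\mathsf B(Y,\eta)$ lies in $W$ and the norms at its points are comparable. Also $c|\xi|\le\|\xi\|_Y\le C|\xi|/\delta$ for $Y\in W'$.

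**Step 1: $U_0$ is locally almost an infinitesimal motion.** Every point of $\Omega$ is within $C\delta$ of $P$. Lemma 8 and (11) therefore give
$$|Z(Y)\cdot\xi|\le C\delta^2\|\xi\|_Y\qquad(Y\in W).$$
Let $X\in W'$ and $\mathsf B=\mathsf B(X,\eta)$. Then $|\Delta Z\cdot\Delta Y|\le C\eta\delta^2$ for pairs in $\mathsf B$. Fix $\eta$ small and $A_2$ large, so that Lemma 7 applies to all these pairs. Using (13) for both $i$, we obtain
$$|\Delta U_0\cdot\Delta Y|\le C\delta^2\qquad(Y,Y'\in\mathsf B).$$

Put $u(\xi)=U_0(X+\xi)-U_0(X)$. Polarization gives
$$u(\xi)\cdot\xi'+u(\xi')\cdot\xi=O(\delta^2)\qquad(\xi,\xi'\in\mathsf B-X).$$
By John's theorem, $\mathsf B-X$ contains a basis $v_1,v_2,v_3$ in which all its points have bounded coordinates. Define a skew-symmetric matrix $J$ by
$$2v_a\cdot Jv_b=u(v_b)\cdot v_a-u(v_a)\cdot v_b.$$
Then $u(\xi)\cdot v_a=v_a\cdot J\xi+O(\delta^2)$. So the field $k(Y)=U_0(X)+J(Y-X)$ satisfies
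$$|(U_0-k)(Y)\cdot\xi|\le C\delta^2\|\xi\|_Y\qquad(Y\in\mathsf B,\ \xi\in\mathbb R^3).\tag{16}$$
In particular $|U_0-k|\le C\delta$ on $\mathsf B$. Since $\mathsf B$ contains a Euclidean ball of radius $c\delta$, (9) gives $|J|\le C$.

**Step 2: gluing.** Choose a maximal family $X_j\in W'$ such that the sets $\mathsf B(X_j,\eta/10)$ are disjoint. By the comparison of norms, the sets $\mathsf B(X_j,\eta/4)$ cover $W'$. By comparison of volumes, the sets $\mathsf B(X_j,\eta)$ have bounded overlap. Normalizing bump functions gives a smooth partition of unity $\chi_j$ near $W'$, subordinate to the latter sets, with $|d\chi_j(\xi)|\le C\|\xi\|_Y$.

Let $k_j$ be the field of Step 1 for $X_j$, and set $\tau=\sum_j\chi_jk_j$. Then
$$d\tau(\xi)=\sum_j\chi_jJ_j\xi+\sum_jd\chi_j(\xi)\,(k_j-U_0).$$
By (16), on $W'$ we have
$$|\tau-U_0|\le C\delta,\qquad|\tau|+|d\tau|\le C,\qquad|\xi\cdot d\tau(\xi)|\le C\delta^2\|\xi\|_Y^2.\tag{17}$$

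**Step 3: a sufficiently curved surface in $W'$.** We use the universal barrier of Nesterov and Nemirovskii [8],
$$b(Y)=\log\int_{\Omega^\circ}(1-\theta\cdot Y)^{-4}\,d\theta.$$
On $(1+4\delta)P$ we have $|b|\le CL$ and $|\nabla b|\le C/\delta$.

The map $\theta\mapsto\theta'=\theta/(1-\theta\cdot Y)$ sends $\Omega^\circ$ onto the convex body $Q=(\Omega-Y)^\circ$, with Jacobian $(1-\theta\cdot Y)^{-4}$. Differentiating $b$ twice and dropping a nonnegative variance term gives
$$D^2b(\xi,\xi)\ge\frac4{|Q|}\int_Q(\theta'\cdot\xi)^2\,d\theta'\ge c\|\xi\|_Y^2.$$
For the last inequality, shrink $Q$ by the factor $1/4$ towards a point where $|\theta'\cdot\xi|$ attains its maximum $\|\xi\|_Y$. On the shrunken copy, $|\theta'\cdot\xi|\ge\|\xi\|_Y/2$.

Let $\tilde\rho$ be a mollification of $\rho_P$ with error at most $\delta/4$. For a small constant $c_1$, the convex function $\Psi=\tilde\rho+c_1\delta b/L$ satisfies $|\Psi-\rho_P|\le\delta/2$ and $|\nabla\Psi|\le C$ on $(1+4\delta)P$. Its level set $\Sigma=\{\Psi=1+3\delta\}$ in that body is a smooth closed convex surface contained in $W'$. Its second fundamental form satisfies
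$$h(\xi,\xi)=\frac{D^2\Psi(\xi,\xi)}{|\nabla\Psi|}\ge\frac{c\delta}L\|\xi\|_Y^2\ge\delta^2|\xi|^2.$$
By (17), Proposition 1 applies with $\kappa=C\delta L$. It gives
$$|\Delta\tau\cdot\Delta Y|\le C\delta L^2\qquad(Y,Y'\in\Sigma).\tag{18}$$

**Step 4: conclusion.** Let $(a_0,a_1)\in\mathcal R$. By Lemma 9 there is $Y\in\Sigma$ with $Y=(a_0+a_1)/2+O(\delta)$. By (10) and (17), $\tau(Y)=(a_0-a_1)/2+O(\delta)$. So (18) gives
$$\big||a_0-a_0'|^2-|a_1-a_1'|^2\big|\le C\delta L^2$$
for all $(a_0,a_1),(a_0',a_1')\in\mathcal R$.

Fix affinely independent points $q_0,\dots,q_3\in S_0$, with corresponding points $\tilde q_0,\dots,\tilde q_3\in S_1$. Translate the two bodies so that $q_0=\tilde q_0=0$. By polarization, inner products of corresponding points agree up to $O(\delta L^2)$. The linear map $M$ with $Mq_k=\tilde q_k$ therefore satisfies
$$M^{\mathsf T}M=\mathrm{Id}+O(\delta L^2),\qquad M^{\mathsf T}a_1=a_0+O(\delta L^2)\quad\text{for all }(a_0,a_1)\in\mathcal R.$$
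Replacing $M$ by its orthogonal polar factor gives $\operatorname{dev}\mathcal R\le C\delta L^2$. This proves Theorem A. ∎

## 6. Proof of Theorem B

We construct two convex graphs with different fine corrugations. The corrugations change distances very little, but their effect on the height accumulates over many scales. Notation in this section is independent of the previous sections, and constants are absolute unless indicated.

For functions of $(x,y)$, write $[\sigma,\zeta]=\sigma_{xx}\zeta_{yy}+\sigma_{yy}\zeta_{xx}-2\sigma_{xy}\zeta_{xy}$.

**Lemma 10.** *For large $n$ there are smooth functions $\sigma,\zeta,e$ on $Q=[\exp(-n^2),1]\times[-n,n]$, with $\zeta$ and $e$ supported in the interior, such that:*

1. *$\sigma\pm\zeta$ are convex, and $\max|\zeta|\ge cn$;*
2. *$[\sigma,\zeta]=e_{xx}$;*
3. *$\left|\int_I e\,dy\right|\le C$ for every line segment $I\subset Q$.*

*Proof.* Put $q=-\log x$ and $\theta=q+y$. Then $x^2\partial_x^2=\partial_q^2+\partial_q$. Define
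$$\mathcal P=\partial_q^2+\partial_q+\partial_y^2,\qquad D_k=(\partial_q+\mathrm ik)^2+(\partial_q+\mathrm ik),\qquad\mathcal D=D_1D_{-1}D_2D_{-2}.$$
The operator $\mathcal D$ is real and has constant term $40$.

Fix a nonzero $\Phi\in C_c^\infty((0,1)\times(-1,1))$, and let $\Psi=n^2\Phi(q/n^2,y/n)$. Set
$$a_0=-10\,\mathcal P\Psi,\qquad z_0=(\partial_q+1)\partial_y\Psi-\tfrac12\mathcal P\Psi,\qquad a=\mathcal Da_0,\qquad z=\mathcal Dz_0,$$
$$\sigma=\tfrac12y^2+q+\tfrac1{10}\cos\theta,\qquad\zeta=z+a\cos\theta.$$
The functions $a_0$, $\partial_qz_0$ and $\partial_y^2z_0$ are bounded uniformly in $n$. Each further $q$-derivative gains a factor $n^{-2}$, and each further $y$-derivative gains $n^{-1}$. Also $z=40n\,\partial_2\Phi+O(1)$, so $\max|\zeta|\ge cn$.

In the frame $(x\partial_x,\partial_y)$, the Euclidean Hessian of a function $g$ is
$$\begin{pmatrix}g_{qq}+g_q&-g_{qy}\\-g_{qy}&g_{yy}\end{pmatrix}.$$
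For $\sigma$ this matrix is at least $\frac12\mathrm{Id}$. For $\zeta$ it is bounded uniformly in $n$. Multiplying $\Phi$ by a small fixed constant gives property 1.

Expand $x^2[\sigma,\zeta]=\sum_{|k|\le2}b_k\exp(\mathrm ik\theta)$, where each $b_k$ is a constant-coefficient linear differential expression in $a$, $z_q$ and $z_{yy}$. The three products in $x^2[\frac1{10}\cos\theta,\,a\cos\theta]$ have nonoscillating parts
$$\tfrac1{20}(a+2a_y-a_{yy}),\qquad\tfrac1{20}(a-a_q-a_{qq}),\qquad\tfrac1{10}(a_{qy}-a).$$
By the choice of $a$ and $z$,
$$b_0=\mathcal Pz+\tfrac1{10}(\partial_q+1)\partial_ya-\tfrac1{20}\mathcal Pa=0.$$

For $k\ne0$, the factor $\mathcal D$ lets us write $b_k=D_ke_k$. Here $e_k$ is compactly supported, $e_{-k}=\overline{e_k}$, and
$$|e_k|+n^2|\partial_qe_k|+n|\partial_ye_k|\le C.$$
The function $e=\sum_{k\ne0}e_k\exp(\mathrm ik\theta)$ satisfies property 2.

Along a segment, $q$ and $y$ are monotone and vary by at most $n^2$ and $2n$. So each $e_k$ has total variation at most $C$ there. If $y$ is constant on the segment, property 3 is trivial. Otherwise write $x=x_0+\alpha y$. As a function of $y$, the phase satisfies
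$$\theta'=1-\alpha/x,\qquad\theta''=(1-\theta')^2.$$
Thus $\theta'$ is monotone, and $\{|\theta'|\le1/2\}$ is an interval of length at most $4$. On each of the at most two remaining intervals, integration by parts bounds $\int e_k\exp(\mathrm ik\theta)\,dy$ by a constant. This proves property 3. ∎

**Two almost isometric graphs.** Extend $\sigma$ to a finite convex function on the plane, and extend $\zeta,e$ by zero. The functions $v_\pm=\sigma\pm\zeta$ are convex.

By property 2, the compactly supported symmetric tensor $m=d\sigma\,d\zeta+e\,dy^2$ satisfies the Saint-Venant condition
$$\partial_y^2m_{11}+\partial_x^2m_{22}-2\partial_x\partial_ym_{12}=-[\sigma,\zeta]+e_{xx}=0.$$
This condition is invariant under linear changes of coordinates. Given $r>0$, use $X=(rx,ry/n)$ as Euclidean coordinates. Then $2m=\operatorname{sym}\nabla W$ for a smooth vector field $W$. Choose a closed rectangle $Q'\subset\operatorname{int}Q$ whose interior contains the supports of $\zeta$ and $e$. Outside $Q'$, the field $W$ is an infinitesimal motion. Subtracting it, we may assume that $W=0$ there.

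For small $t$, the formula
$$f\big(X,-tv_+(X)\big)=\big(X+t^2W(X),\,-tv_-(X+t^2W(X))\big)$$
defines a homeomorphism between the two graphs. It is the identity except over $Q'$. Over $Q$, the metric $g_+$ of the first graph and the pulled-back metric $g_-$ of the second are smooth $O_{n,r}(t^2)$ perturbations of the Euclidean metric, and
$$g_--g_+=4t^2e\,dy^2+O_{n,r}(t^4).$$

Let $X,X'\in Q'$. For small $t$, shortest paths between the points over them stay over $\operatorname{int}Q$. By first variation of length along the segment $[X,X']$ and property 3, the two distances differ by at most
$$2t^2\frac{|y-y'|}{|X-X'|}\Big|\int_{[X,X']}e\,dy\Big|+O_{n,r}(t^4)\le\frac{Ct^2n}r,\tag{19}$$
once $t$ is small in terms of $n$ and $r$. On the other hand, $f$ moves some point by at least $ctn$.

**The body.** In the upper half of the unit ball, choose infinitely many pairwise disjoint closed solid caps. In the $k$-th cap, take the plane parallel to the base at half the height. Choose $r_k$ so that the square $[-r_k,r_k]^2$ of that plane lies in the interior of the cap. Choose $n_k$ with $n_kr_k\to\infty$.

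Cut the ball along the graph of $-t_kv_+$ over this plane, with parameters $n_k,r_k$ and with height measured outward. Take $t_k$ so small that the removed part lies in the $k$-th cap, the graphs over $Q$ lie in the interior of that cap, (19) holds, and $t_k^2n_k/r_k\to0$.

Let $K$ be the result of all these cuts. It is an intersection of closed convex sets and contains the lower half-ball, so it is a convex body. Define $K_k'$ in the same way, but with $v_-$ in the $k$-th cut. Extend the $k$-th map $f$ by the identity to a homeomorphism $f_k:\partial K\to\partial K_k'$, with graph $\mathcal R_k$.

Given a shortest path on either surface, apply (19) to the part between its first and last points over $Q'$. The rest of the path lies on both surfaces. Hence $\mathcal R_k$ is an $\varepsilon_k$-correspondence with $\varepsilon_k=Ct_k^2n_k/r_k\to0$.

The map $f_k$ fixes the lower hemisphere. An isometry within $\eta$ of $f_k$ therefore moves every point of the unit ball by at most $C\eta$. Since $f_k$ moves some point by at least $ct_kn_k$,
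$$\frac{\operatorname{dev}\mathcal R_k}{\sqrt{\varepsilon_k}}\ge c\sqrt{n_kr_k}\longrightarrow\infty.\qquad∎$$
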